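\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Cov}{Cov}

\title[Limit shapes for branching rules]{Limit shapes and Gaussian fluctuations for branching rules of classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We restrict an irreducible representation of a classical group along a homomorphism from a product of classical groups with ranks of order $n$, and choose an irreducible component with probability proportional to its dimension. For all homomorphisms given by tensors of bounded order, we prove a law of large numbers and a central limit theorem for its highest weight, with explicit limit shape and covariance. This covers all classical symmetric pairs, Kronecker coefficients and plethysms. When the homomorphism has many more than $n^2$ nonzero weights, no assumption on the representation is needed, and the limit shape is a semicircle or belongs to an explicit two-parameter family.
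\end{abstract}

\maketitle

\section{Introduction}

We study the typical irreducible component in a branching rule when the groups have large rank. Let $\varphi:H\to G$ be a homomorphism of compact connected Lie groups, and let $V_\la$ be the irreducible representation of $G$ with highest weight $\la$. Its restriction to $H$ decomposes as $\bigoplus_\mu c^\la_\mu V_\mu$, and
\begin{equation}\label{eq:measure}
\PP(\mu)=\frac{c^\la_\mu\,\dim V_\mu}{\dim V_\la}
\end{equation}
is a probability measure on the highest weights of $H$. For suitable $\varphi$ the multiplicities $c^\la_\mu$ are the Littlewood--Richardson, Kronecker or plethysm coefficients. The problem is to decide whether the random diagram $\mu$ has a limit shape, to find it, and to describe the fluctuations around it.

For fixed groups and growing $\la$, the asymptotics of \eqref{eq:measure} is known for every subgroup, see \cite{He,CS1}. For growing rank, a general theory has been developed for two operations: tensor products, and restriction to a smaller group of the same classical series. Biane \cite{Bi1} and Collins and \'Sniady \cite{CS2} treated unitary groups with weights growing faster than the rank (see also \cite{CNS}). For weights comparable to the rank, Bufetov and Gorin proved the law of large numbers for these two operations in all classical series \cite{BG1}, and the central limit theorem for unitary groups \cite{BG2,BG3}.

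For other homomorphisms, the results known to us concern special representations. Panova \cite{Pa} proved that symmetric boxed plane partitions have a limit shape, using as a generating function the character of $SO(2n+1)$ with rectangular highest weight, restricted to $U(n)$. Skew Howe duality gives explicit measures for exterior algebras, whose limit shapes are found in \cite{NPS}. Tensor powers of $\mathbb C^n$ are studied in \cite{Bi2,Me}, and characters of $U(\infty)$ in \cite{BK,BBO}.

Here we solve the problem for all homomorphisms of \emph{bounded degree}. The group $G$ is classical, and $H$ is a product of a fixed number of classical groups with ranks of order $n$. Bounded degree means that the weights of $H$ in the defining representation of $G$ have bounded $\ell^1$-norm. This holds whenever that representation consists of tensors of bounded order, with arbitrary multiplicities. Some condition on $\varphi$ is necessary, since every representation of $H$ is the restriction of a defining representation. Our results can be summarized as follows.

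\begin{theorem}[Theorems \ref{t:main} and \ref{t:large}]
Let $\varphi:H\to G$ be a sequence of nontrivial homomorphisms of bounded degree, whose numerical invariants \eqref{eq:theta} converge. If the highest weights $\la$ converge in the sense of \eqref{eq:xi}, then the moments of the counting measures of $\mu$ have deterministic limits, and the centered polynomial linear statistics of $\mu$ converge jointly to Gaussian random variables. The limits and the covariances are given by \eqref{eq:K}, \eqref{eq:cov}, \eqref{eq:Psi} and \eqref{eq:Xi}.

If the number of nonzero weights of $\varphi$ is much larger than $n^2$, then $\la$ may be arbitrary. After a shift and a rescaling, every subsequential limit shape is then a semicircle law or a member of the two-parameter family \eqref{eq:planch}.
\end{theorem}

The invariants \eqref{eq:theta} are bounded, so they always converge along a subsequence. We work out the ten families of classical symmetric pairs in Corollary~\ref{c:sym}, Kronecker coefficients in Corollary~\ref{c:kron}, and plethysms in Corollary~\ref{c:pleth}. The first of these includes the central limit theorem for tensor products of orthogonal and symplectic groups.

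As in \cite{BG1,Pa}, we use the normalized character of $V_\la$ as a moment generating function for $\mu$. Gorin and Panova \cite{GP} showed that such characters are asymptotically multiplicative when the number of variables is fixed. This is not enough here, for two reasons. One variable of $H$ may occupy an unbounded number of variables of $G$. Also, $\la$ may be so thin on the scale of $G$ that the usual leading term vanishes. Proposition~\ref{p:mult} gives a form of multiplicativity in all the variables, with errors proportional to the size of $\la$. We derive it by an expansion in monotone walks on the symmetric group, a method developed for unitary matrix integrals in \cite{GGN,BCGLS} and applied to Schur functions in \cite{No}. The same expansion converts characters of $H$ into cumulants of $\mu$, in all four classical series.

Section~\ref{s:prelim} fixes the notation and gives the exact formulas. The asymptotic analysis is in Section~\ref{s:asymp}. The limit shape and the fluctuations are obtained in Section~\ref{s:main}, and arbitrary highest weights are treated in Section~\ref{s:large}.

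\section{Preliminaries}\label{s:prelim}

\subsection{Basic definitions}
We use \cite{FH} for representation theory and \cite{Mac} for symmetric functions.

A classical group of rank $k$ is one of the compact groups $U(k)$, $SO(2k+1)$, $Sp(2k)$, $SO(2k)$. We put $\eta=1$ for the first, $\eta=2$ for the other three, and $\hat k=\eta k$. In the standard coordinates the half-sum of positive roots is, respectively,
$$\rho_i=\tfrac{k+1}2-i,\qquad k-i+\tfrac12,\qquad k-i+1,\qquad k-i.$$
A representation means a finite-dimensional unitary representation of the Lie algebra. Thus spin representations and real powers of the determinant are allowed.

All objects depend on a parameter $n\to\infty$. We choose scaling factors $h_n>0$ with $h_n\to h\in[0,\infty)$. The choice $h_n=1$ corresponds to weights comparable to the rank, and $h=0$ to larger weights. For a highest weight $\mu$ of a group of rank $k$, put $\ell_i=h_n(\mu_i+\rho_i)/\hat k$ and define the counting measure
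$$m[\mu]=\frac1k\sum_{i=1}^k\delta_{\ell_i}\quad(\eta=1),\qquad\quad m[\mu]=\frac1{2k}\sum_{i=1}^k(\delta_{\ell_i}+\delta_{-\ell_i})\quad(\eta=2).$$
A sequence of moments $m_r$ is encoded by its Cauchy series $C(u)=u^{-1}+\sum_{r\ge1}m_ru^{-r-1}$, or by the inverse series $K(z)=z^{-1}+m_1+\cdots$, for which $C(K(z))=z$. As the rank grows, $m[0]$ converges to the uniform measure on $[-h/2,h/2]$. We denote its series by $C_0$ and $K_0$, so that
$$K_0(z)=\frac h2\coth\frac{hz}2,\qquad\text{and } K_0(z)=\frac1z\ \text{ if }h=0.$$

Throughout, $H=\prod_aH_a$ is a product of a fixed number of classical groups. The factor $H_a$ has a fixed type, rank $n_a$ and parameter $\eta_a$, and
$$\tau_a=\lim n/\hat n_a\in(0,\infty).$$
Any representation $V$ of $H$ defines a random highest weight $\mu=(\mu^a)_a$ as in \eqref{eq:measure}. Its linear statistics are
$$X^a_r=\hat n_a\int x^r\,m[\mu^a](dx),\qquad r\ge1.$$

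\begin{definition}\label{d:gauss}
Let $\Psi_a(z)$ and $\Xi_{ab}(z,w)$ be formal power series. A sequence of representations of $H$ is \emph{asymptotically Gaussian with data} $(\Psi,\Xi)$ if the following hold.

(i) The moments of $m[\mu^a]$ converge in $L^2$ to constants, whose Cauchy series $C_a$ has the inverse
\begin{equation}\label{eq:K}
K_a(z)=K_0(z)+\Psi_a'(z).
\end{equation}

(ii) The covariances converge, and with $z=C_a(u)$, $w=C_b(v)$ we have
\begin{equation}\label{eq:cov}
\sum_{r,r'\ge1}\lim_{n\to\infty}\frac{\Cov(X^a_r,X^b_{r'})}{rr'\,u^rv^{r'}}=\Xi_{ab}(z,w)+\mathbf 1_{a=b}\log\frac{K_0(z)^{\eta_a}-K_0(w)^{\eta_a}}{u^{\eta_a}-v^{\eta_a}}.
\end{equation}

(iii) Each joint cumulant of order $j\ge3$ of the $X^a_r$ is $O(n^{2-j})$.
\end{definition}

By (ii) and (iii), the variables $X^a_r-\E X^a_r$ converge jointly, in moments and in distribution, to a Gaussian family. If $\Psi_a$ converges near $0$, then $C_a$ is analytic at infinity, so the limiting moments grow at most exponentially. In that case $m[\mu^a]$ converges weakly, in probability, to a compactly supported measure, which is the \emph{limit shape}.

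\subsection{Normalized characters}
The normalized character $\chi_V(z)$ is the average of $e^{\langle\omega,z\rangle}$ over the weights $\omega$ of $V$, counted with multiplicity. We write $\chi_\mu$ when $V=V_\mu$.

Consider one classical group of rank $k$. Let $A_l(z)$ be the alternating sum of $e^{\langle l,z\rangle}$ over the Weyl group, and let $\Delta(z)=\prod_{\alpha>0}\langle\alpha,z\rangle$. The Bessel function is $B_l(z)=\Delta(\rho)A_l(z)/(\Delta(l)\Delta(z))$. Weyl's character, dimension and denominator formulas give
\begin{equation}\label{eq:weyl}
\chi_\mu(z)B_\rho(z)=B_{\mu+\rho}(z),\qquad B_\rho(z)=\prod_{\alpha>0}\frac{\sinh(\langle\alpha,z\rangle/2)}{\langle\alpha,z\rangle/2}.
\end{equation}
Up to a constant, $A_l(z)$ is $\det[e^{l_iz_j}]$ for $U(k)$, is $\det[\sinh l_iz_j]$ for $SO(2k+1)$ and $Sp(2k)$, and is $\det[\cosh l_iz_j]+\det[\sinh l_iz_j]$ for $SO(2k)$. In the last case the second determinant contributes to $B_l$ a multiple of $z_1\cdots z_k$. Expand the entries in Taylor series and apply the Cauchy--Binet formula. In degrees less than $k$ we obtain
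\begin{equation}\label{eq:bessel}
B_{\mu+\rho}(h_nz)=\sum_\nu s_\nu(\ell_1^\eta,\dots,\ell_k^\eta)\,s_\nu(z_1^\eta,\dots,z_k^\eta)\prod_{\zeta\in Z}\prod_{\square\in\nu}\Big(1+\frac{\mathrm{ct}(\square)+\zeta}k\Big)^{-1}.
\end{equation}
Here $s_\nu$ is the Schur function and $\mathrm{ct}(i,j)=j-i$ is the content of a box. The set $Z$ has $\eta$ elements: it is $\{0\}$, $\{0,\frac12\}$ and $\{0,-\frac12\}$ in the three cases above.

\subsection{Generating functions}
Return to $H$, with variables $z=(z^a_i)$, and put
$$x^a_i=(z^a_i)^{\eta_a},\qquad p^a_r=\sum_i(x^a_i)^r.$$
In degrees less than $\min n_a$, a Weyl-invariant series is a series in the $p_r^a$ in a unique way. Unless stated otherwise, identities, limits and bounds for series are meant one coefficient at a time, for large $n$. We may therefore treat the $p^a_r$ as independent variables.

Let $T_{a,\zeta}$ be the linear operator which acts only on the alphabet $x^a$, by
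$$T_{a,\zeta}\,s_\nu(x^a)=\prod_{\square\in\nu}\Big(1+\frac{\mathrm{ct}(\square)+\zeta}{n_a}\Big)s_\nu(x^a).$$
Let $T$ be the product of the $T_{a,\zeta}$ over all $a$ and all $\zeta$ in the set $Z$ of $H_a$. Since $\chi_V=\E\chi_\mu$, formulas \eqref{eq:weyl}, \eqref{eq:bessel} and the Cauchy identity give
\begin{equation}\label{eq:mgf}
T\big[\chi_V(h_nz)B_\rho(h_nz)\big]=\E\exp\Big(\sum_a\sum_{r\ge1}\frac{X^a_{\eta_ar}\,p^a_r}{\eta_ar}\Big).
\end{equation}
When $\eta_a=2$ the statistics with odd index vanish. So the right side is the joint moment generating function of all the linear statistics.

\section{Asymptotics I: characters and cumulants}\label{s:asymp}

\subsection{Tame series}
Write a series without constant term as
$$F=\sum_{j\ge1}\frac1{j!}\sum F[(a_1,r_1),\dots,(a_j,r_j)]\,\frac{p^{a_1}_{r_1}\cdots p^{a_j}_{r_j}}{r_1\cdots r_j},$$
with symmetric coefficients. The numbers $n^{j-2}F[(a_1,r_1),\dots,(a_j,r_j)]$ are the \emph{normalized coefficients of order $j$}. A sequence $F$ is \emph{tame} if each normalized coefficient is bounded and those of orders $1$ and $2$ converge. Its leading terms are then
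$$F_a(x)=\lim\frac1{n_a}\sum_rF[(a,r)]\frac{x^r}r,\qquad F_{ab}(x,x')=\lim\sum_{r,r'}F[(a,r),(b,r')]\frac{x^rx'^{r'}}{rr'}.$$
Let $F(x)$ and $F(x,x')$ denote $F$ with only one or two nonzero variables. We call $F(x,x')-F(x)-F(x')$ the \emph{mixed part}.

\begin{lemma}\label{l:mono}
The sequence $F$ is tame if and only if, for every monomial in exactly $j$ distinct variables $x^a_i$, its coefficient times $n^{j-2}$ is bounded, and converges when $j\le2$. In that case $F_a$ is the limit of $F(x^a_1)/n_a$, and $F_{ab}$ is the limit of the mixed part in $x^a_1,x^b_2$.
\end{lemma}

\begin{proof}
A product of $j$ power sums is a combination of monomial symmetric functions with at most $j$ parts. The coefficients do not depend on $n$, and exactly one term has $j$ parts. So the two families of normalized coefficients are related by a triangular matrix with fixed nonzero diagonal, whose other entries are $O(1/n)$.
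\end{proof}

For one unitary factor, the next two lemmas are forms of known relations between moments and higher order free cumulants \cite{CMSS,BCGLS}. See also \cite{Xu} for Bessel generating functions at general temperature. We give proofs, since we need several alphabets, the shift $\zeta$, and polynomial dependence on $F$ at finite $n$.

\begin{lemma}\label{l:poly}
Let $\wt F=\log(T_{a,\zeta}^{\pm1}e^F)$ or $\wt F=\log(T^{\pm1}e^F)$. Each normalized coefficient of $\wt F$ of order $j$ is a polynomial $Q_n$ in a fixed finite set of normalized coefficients of $F$. The polynomials $Q_n$ do not depend on $F$, have bounded degree, and converge to a polynomial $Q$ which involves only coefficients of order at most $j$. In particular, $\wt F$ is tame if $F$ is.
\end{lemma}

\begin{proof}
The assertion is preserved under composition, so we consider $T_{a,\zeta}^{\pm1}$.

Take a finite ordered set whose points are colored by the factors of $H$, and consider the permutations $\pi$ which preserve the colors. Write $\#\pi$ for the number of cycles. Let $F[\pi]$ and $p_\pi$ be the coefficient and the product of power sums indexed by the colors and lengths of the cycles. By the exponential formula,
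\begin{equation}\label{eq:expf}
e^F=\sum_{(D_b)}\frac1{\prod_bD_b!}\sum_\pi f(\pi)\,p_\pi,\qquad f(\pi)=\sum_{\mathcal P}\prod_{B\in\mathcal P}F[\pi|_B].
\end{equation}
Here the set has $D_b$ points of color $b$, and $\mathcal P$ runs over its partitions into $\pi$-invariant blocks. Fix such a set, with $D$ points in total.

For a point $k$ of color $a$, let $J_k$ be the sum of the transpositions $(i\,k)$ over the points $i<k$ of color $a$. By Jucys' theorem \cite{Ju}, a symmetric function of the $J_k$ acts in the irreducible representation $\nu$ of the symmetric group by its value on the contents of $\nu$. Hence $T_{a,\zeta}^{\pm1}$ multiplies $f$, in the group algebra, by $\prod_k(1+(J_k+\zeta)/n_a)^{\pm1}$. Expanding in powers of the $J_k$, we find that the class function of $e^{\wt F}$ is
$$\wt f(\pi)=\sum_{\mathbf t}c(\mathbf t)\,n_a^{-q}f(\pi'),\qquad \pi'=\pi t_1\cdots t_q.$$
The sum is over sequences $\mathbf t=(t_1,\dots,t_q)$ of transpositions of color $a$ whose larger elements weakly increase. If $k$ is the larger element $q_k$ times, then $c(\mathbf t)$ is the product over $k$ of the coefficients of $x^{q_k}$ in $(1+\zeta/n_a+x)^{\pm1}$. Thus $|c(\mathbf t)|\le2^{D+q}$, and $c(\mathbf t)$ converges as $n\to\infty$. There are at most $D^{2q}$ sequences of length $q$, so the sum converges absolutely for large $n$.

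Insert \eqref{eq:expf} for $f(\pi')$. The blocks of $\mathcal P$ and the transpositions $t_i$ together divide the set into connected components, which are $\pi$-invariant. Monotone sequences on the components merge in exactly one way into a monotone sequence, and the weights multiply. Comparing with \eqref{eq:expf} for $\wt F$ and using induction on $D$, we see that $\wt F[\pi]$ is the sum over the connected pairs $(\mathbf t,\mathcal P)$. Therefore
\begin{equation}\label{eq:conn}
n^{\#\pi-2}\wt F[\pi]=\sum_{(\mathbf t,\mathcal P)\text{ connected}}c(\mathbf t)\Big(\frac n{n_a}\Big)^qn^{-g}\prod_{B\in\mathcal P}n^{\#(\pi'|_B)-2}F[\pi'|_B],
\end{equation}
where $g=q-2(|\mathcal P|-1)+\#\pi'-\#\pi$.

We claim that $g\ge0$. Pass from $\pi'$ to $\pi$ by multiplying by $t_q,\dots,t_1$ in turn. Start from the partition $\mathcal P$, and merge two blocks whenever a transposition connects them. The current permutation always preserves the current blocks. So each of the $|\mathcal P|-1$ merging steps joins two cycles. Each of the other steps adds at most one cycle. Hence
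$$\#\pi\le\#\pi'-(|\mathcal P|-1)+(q-|\mathcal P|+1),$$
which is the claim.

If $g=0$, then every non-merging step splits a cycle. A merging step turns blocks with $j_1$ and $j_2$ cycles into a block with $j_1+j_2-1\ge\max(j_1,j_2)$ cycles. So in this case $\#(\pi'|_B)\le\#\pi$ for all $B\in\mathcal P$.

Finally, $g\ge q-3D$. Thus only finitely many terms of \eqref{eq:conn} have $g=0$, and all other terms together contribute $O(1/n)$ to each coefficient of the polynomial. The terms with $g=0$ give $Q$.
\end{proof}

\begin{lemma}\label{l:lead}
Let $F$ be tame and $\wt F=\log(Te^F)$. Put $x_a(y)=y\big(1+y\wt F_a'(y)\big)^{\eta_a}$. Then, with $x=x_a(y)$ and $x'=x_b(y')$,
$$y\wt F_a'(y)=xF_a'(x),\qquad \wt F_{ab}(y,y')=F_{ab}(x,x')+\mathbf 1_{a=b}\log\frac{1/x-1/x'}{1/y-1/y'}.$$
\end{lemma}

\begin{proof}
It suffices to prove these formulas for one operator $T_{a,\zeta}$, with exponent $1$ in $x_a$ and with $x_b(y)=y$ for $b\ne a$. Indeed, under composition the quantity $xF_a'(x)$ is preserved and the logarithms telescope.

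By Lemma~\ref{l:poly}, a given coefficient of the leading terms of $\wt F$ depends on only finitely many coefficients of the leading terms of $F$. So we may assume that the latter are polynomials and that
$$F=\sum_bn_b\sum_iF_b(x^b_i)+\frac12\sum_{b,b'}\sum_{i,i'}F_{bb'}(x^b_i,x^{b'}_{i'}).$$

Let $S,S'$ be independent, with density proportional to $s^{n_a+\zeta-2}e^{-n_as}$ on $s>0$. For a symmetric series $\Phi$ in two variables of color $a$ we have
\begin{equation}\label{eq:gamma}
(y-y')\,(T_{a,\zeta}\Phi)(y,y')=\frac{\E\big[(Sy-S'y')\,\Phi(Sy,S'y')\big]}{\E S}.
\end{equation}
To check this, note that $(y-y')s_\nu(y,y')=y^{\nu_1+1}y'^{\nu_2}-y^{\nu_2}y'^{\nu_1+1}$, and that $\E S^{\nu_1+1}\E S^{\nu_2}/\E S$ is the eigenvalue of $T_{a,\zeta}$ on $s_\nu$. Setting $y'=0$ gives
\begin{equation}\label{eq:gamma1}
(T_{a,\zeta}\Phi)(y)=\E[S\,\Phi(Sy)]/\E S.
\end{equation}

Take $\Phi=e^F$. Restricting $S,S'$ to $[\frac12,\frac32]$ changes each of their moments by an exponentially small amount. The Taylor coefficients of $e^F$ grow polynomially in $n$, so this does not affect the limits that we need. The integrals in $s$ and $s'$ now have separate phases, of the form
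$$n_a\big(F_a(sy)-s+\log s\big),$$
and an analytic amplitude which does not depend on $n$. For $y=0$ the phase has a unique maximum on the segment, at $s=1$, and it is nondegenerate. So the saddle point method applies uniformly for small complex $y$, at a critical point $s=s(y)$ near $1$. With $x=sy$, the critical point equation is $s=1+xF_a'(x)$.

From \eqref{eq:gamma1} we get $\wt F_a(y)=F_a(x)-s+1+\log s$. Differentiation gives $y\wt F_a'(y)=xF_a'(x)=s-1$, and so $x=y(1+y\wt F'_a(y))$. Dividing \eqref{eq:gamma} by two copies of \eqref{eq:gamma1}, and using $\E S\to1$, we get
$$e^{\wt F_{aa}(y,y')}=\frac{x-x'}{(y-y')\,s(y)s(y')}\,e^{F_{aa}(x,x')}=\frac{1/x-1/x'}{1/y-1/y'}\,e^{F_{aa}(x,x')}.$$
All limits are uniform limits of analytic functions, so they also hold for Taylor coefficients. If $y'$ has a color $b\ne a$, we use \eqref{eq:gamma1} with $y'$ as a parameter and obtain $\wt F_{ab}(y,y')=F_{ab}(x,y')$. If no variable has color $a$, the operator acts trivially.
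\end{proof}

\subsection{From characters to linear statistics}
For a unitary group and $h_n=1$, criteria of the following kind were proved in \cite{BG2,BG3}.

\begin{proposition}\label{p:transfer}
Suppose that $\log\chi_V(h_nz)$ is tame. Let $\Psi_a$ be the limit of its restriction to the variable $z^a_1$, divided by $\hat n_a$. Let $\Xi_{ab}$ be the limit of its mixed part in $z^a_1,z^b_2$. Then $V$ is asymptotically Gaussian with data $(\Psi,\Xi)$.
\end{proposition}

\begin{proof}
By \eqref{eq:weyl}, $\log B_\rho(h_nz)$ is a sum over the roots, and each term involves at most two variables, of the same color. It is tame by Lemma~\ref{l:mono}. Its restriction to $z^a_1=z$, divided by $\hat n_a$, tends to $\log\frac{\sinh(hz/2)}{hz/2}$, whose derivative is $K_0(z)-1/z$. By the identity $\coth\alpha-\coth\beta=\sinh(\beta-\alpha)/(\sinh\alpha\sinh\beta)$, its mixed part tends to
$$\mathbf 1_{a=b}\log\frac{K_0(z)^{\eta_a}-K_0(w)^{\eta_a}}{z^{-\eta_a}-w^{-\eta_a}}.$$

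Thus $F=\log\chi_V(h_nz)+\log B_\rho(h_nz)$ is tame, and so is $\wt F=\log(Te^F)$. By \eqref{eq:mgf}, the coefficients of $\wt F$ are the joint cumulants of the variables $X^a_{\eta_ar}/\eta_a$. This gives all the convergence statements and bounds in Definition~\ref{d:gauss}.

To identify the limits, put $y=u^{-\eta_a}$ and $z=C_a(u)$ in Lemma~\ref{l:lead}. Then $1+y\wt F_a'(y)=uz$, and hence $x=z^{\eta_a}$. The first formula of the lemma becomes
$$uz-1=z\big(\Psi_a'(z)+K_0(z)-1/z\big),$$
which is \eqref{eq:K}. With $y'=v^{-\eta_b}$, the second formula becomes \eqref{eq:cov}.
\end{proof}

\subsection{Multiplicativity in all variables}
Let $G$ be a classical group of a fixed type, with parameter $\eta$ and rank $N\to\infty$. Let $\eps_n>0$ with $\eps_n\to\eps\in[0,\infty)$. Our assumption on the highest weights $\la$ of $G$ is that the limits
\begin{equation}\label{eq:xi}
\xi_r=\lim_{n\to\infty}\frac1{\eps_n}\int x^r\,\big(m[\la]-m[0]\big)(dx),\qquad r\ge1,
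\end{equation}
exist. If $\eps>0$, this just says that the moments of $m[\la]$ converge. The case $\eps=0$ describes thin highest weights.

Let $K(z;t)$ be the inverse of the series $C_0(u)+t\sum_r\xi_ru^{-r-1}$. Define $\psi$ and $\Lambda$ by $\psi(0)=0$ and
\begin{equation}\label{eq:psi}
\psi'(z)=\frac{K(z;t)-K_0(z)}t\bigg|_{t=\eps},\qquad
\Lambda(z,w)=\frac1t\log\frac{K(z;t)^\eta-K(w;t)^\eta}{K_0(z)^\eta-K_0(w)^\eta}\bigg|_{t=\eps}.
\end{equation}
Each Taylor coefficient on the right is a polynomial in $t$, so the value $\eps=0$ is allowed. In that case differentiation in $t$ gives
\begin{equation}\label{eq:psi0}
\psi(z)=\sum_{r\ge1}\frac{\xi_r}{rK_0(z)^r},\qquad
\Lambda(z,w)=\eta\,\frac{K_0(z)^{\eta-1}\psi'(z)-K_0(w)^{\eta-1}\psi'(w)}{K_0(z)^\eta-K_0(w)^\eta}.
\end{equation}
If the $\xi_r$ grow at most exponentially, then $\psi$ is analytic at $0$, by the inverse function theorem.

\begin{proposition}\label{p:mult}
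Under assumption \eqref{eq:xi} we have, for $y=(y_1,\dots,y_N)$,
\begin{equation}\label{eq:mult}
\frac1{\eps_n}\log\chi_\la(h_ny)=\hat N\sum_{i=1}^N\psi_n(y_i)+\frac12\sum_{i,i'=1}^N\Lambda_n(y_i,y_{i'})+\sum_{j\ge3}N^{2-j}W_{j,n}.
\end{equation}
Here $\psi_n\to\psi$ and $\Lambda_n\to\Lambda$. They are series in the $\eta$-th powers of their arguments, they vanish when an argument is zero, and $\Lambda_n$ is symmetric. The series $W_{j,n}$ consists of products of $j$ power sums $\sum_iy_i^{\eta r}$, and each of its coefficients is bounded in $n$.
\end{proposition}

\begin{proof}
We use the preceding notation for the group $G$, with $N$ as the large parameter. Let $\mathbf m=(m_r)$ be any sequence of numbers, with $m_r=0$ for odd $r$ if $\eta=2$. Put
$$F^{\mathbf m}=\log\Big(T^{-1}\exp\Big(N\sum_rm_{\eta r}\frac{p_r}r\Big)\Big).$$
By Lemma~\ref{l:poly}, each normalized coefficient of $F^{\mathbf m}$ is a polynomial $Q_N(\mathbf m)$ of bounded degree, and $Q_N\to Q$.

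Let $\mathbf m_n$ be the moments of $m[0]$, and let $\mathbf m_\infty$ be their limits. The moments of $m[\la]$ are $\mathbf m_n+\eps_n\xi^{(n)}$, where $\xi^{(n)}\to\xi$. By \eqref{eq:weyl} and \eqref{eq:bessel},
$$\log\chi_\la(h_ny)=F^{\mathbf m_n+\eps_n\xi^{(n)}}-F^{\mathbf m_n}.$$
The quotient $\big(Q_N(\mathbf m+t\xi)-Q_N(\mathbf m)\big)/t$ is a polynomial in $(\mathbf m,\xi,t)$ whose coefficients converge. So every normalized coefficient of $\eps_n^{-1}\log\chi_\la(h_ny)$ converges, with limit
\begin{equation}\label{eq:dq}
\frac{Q(\mathbf m_\infty+t\xi)-Q(\mathbf m_\infty)}t\bigg|_{t=\eps}.
\end{equation}
Grouping the terms by the number of power sums gives \eqref{eq:mult}.

It remains to find $Q$ in orders $1$ and $2$. Fix $\mathbf m$, and let $K$ be the inverse of its Cauchy series. Apply Lemma~\ref{l:lead} to the tame sequence $F^{\mathbf m}$, with the same substitution as in the proof of Proposition~\ref{p:transfer}. Here $\wt F$ has no terms of order $2$. We find that the restriction of $F^{\mathbf m}/\hat N$ to one variable tends to a series with derivative $K(z)-1/z$, and that the mixed part of $F^{\mathbf m}$ tends to
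$$\log\frac{K(z)^\eta-K(w)^\eta}{z^{-\eta}-w^{-\eta}}.$$
Substitution into \eqref{eq:dq} gives \eqref{eq:psi}.
\end{proof}

\section{Limit shape and fluctuations}\label{s:main}

\subsection{Homomorphisms of bounded degree}
Let $\varphi:H\to G$ be nontrivial. After conjugation it maps the standard maximal torus of $H$ into that of $G$. In coordinates it is then given by
$$y_i=\langle\omega(i),z\rangle,\qquad i=1,\dots,N,$$
with integer vectors $\omega(i)$. We assume that $\varphi$ has bounded degree, that is, $\|\omega(i)\|_1\le d$ for a constant $d$. Let $M\le N$ be the number of indices with $\omega(i)\ne0$.

Let $\Omega$ be the multiset of nonzero weights of $H$ in the defining representation of $G$. It consists of the nonzero $\omega(i)$ if $\eta=1$, and of the nonzero $\pm\omega(i)$ if $\eta=2$. Let $\omega=(\omega^a_i)$ be a uniformly random element of $\Omega$. Then
\begin{equation}\label{eq:pull}
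\sum_{i=1}^Ny_i^{\eta r}=M\,\E\langle\omega,z\rangle^{\eta r},\qquad r\ge1.
\end{equation}

\begin{lemma}\label{l:weights}
We have $n=O(M)$. For fixed $k$, the probability that $k$ given coordinates of $\omega$ are all nonzero is $O(n^{-k})$. The probability that, in addition, one of them is not $\pm1$ is $O(n^{-k-1})$.
\end{lemma}

\begin{proof}
The multiset $\Omega$ is invariant under permutations of the coordinates of each color, and its elements have between $1$ and $d$ nonzero coordinates. For large $n$, each orbit therefore has at least $\min n_a$ elements. Averaging over the permutations gives the second assertion.

For the third, suppose that one of the given coordinates satisfies $\omega^a_i\ge2$. Fix a further coordinate $i'$ of the same color. The case $\omega^a_{i'}\ne0$ has probability $O(n^{-k-1})$. If $\omega^a_{i'}=0$, subtract from $\omega$ the root $e^a_i-e^a_{i'}$. By the representation theory of $\mathfrak{sl}_2$, the new weight has at least the multiplicity of $\omega$. It is nonzero in $k+1$ given coordinates, so this case also has probability $O(n^{-k-1})$. The case $\omega_i^a\le-2$ is symmetric.
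\end{proof}

In particular $N\to\infty$. From now on we take
\begin{equation}\label{eq:eps}
\eps_n=\frac{n^2}{M\hat N}.
\end{equation}
For signs $\sigma,\sigma'\in\{\pm1\}$ we assume that the following limits exist:
\begin{equation}\label{eq:theta}
\begin{gathered}
\theta_a^\sigma=\lim n\,\PP(\omega^a_1=\sigma),\qquad
\theta_{ab}^{\sigma\sigma'}=\lim n^2\,\PP(\omega^a_1=\sigma,\ \omega^b_2=\sigma'),\\
\kappa=\lim M/\hat N,\qquad \eps=\lim\eps_n.
\end{gathered}
\end{equation}
By Lemma~\ref{l:weights} all these sequences are bounded.

\begin{theorem}\label{t:main}
Let $\varphi$ have bounded degree and satisfy \eqref{eq:theta}. Let $\la$ satisfy \eqref{eq:xi} with $\eps_n$ as in \eqref{eq:eps}. Then the restriction of $V_\la$ to $H$ is asymptotically Gaussian with data
\begin{align}
\Psi_a(z)&=\tau_a\big(\theta_a^+\psi(z)+\theta_a^-\psi(-z)\big),\label{eq:Psi}\\
\Xi_{ab}(z,w)&=\sum_{\sigma,\sigma'}\Big(\theta^{\sigma\sigma'}_{ab}\big[\psi(\sigma z+\sigma'w)-\psi(\sigma z)-\psi(\sigma'w)\big]+\kappa\,\theta_a^\sigma\theta_b^{\sigma'}\Lambda(\sigma z,\sigma'w)\Big).\label{eq:Xi}
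\end{align}
A tensor product of a fixed number of such restrictions, with the same $H$ and $h_n$, is asymptotically Gaussian, and its data are the sums of the data of the factors. If the $\xi_r$ grow at most exponentially, then each $\mu^a$ has a compactly supported limit shape.
\end{theorem}

\begin{proof}
Let $V$ be the restriction. Substitute $y_i=\langle\omega(i),z\rangle$ into \eqref{eq:mult} and use \eqref{eq:pull}. With $\omega'$ an independent copy of $\omega$, we obtain
\begin{equation}\label{eq:restr}
\log\chi_V(h_nz)=n^2\,\E\psi_n(\langle\omega,z\rangle)+\frac{n^2M}{2\hat N}\,\E\Lambda_n(\langle\omega,z\rangle,\langle\omega',z\rangle)+\frac{n^2}\eta\sum_{j\ge3}\Big(\frac MN\Big)^{j-1}W^*_{j,n}.
\end{equation}
Here $W^*_{j,n}$ is $W_{j,n}$ with each power sum replaced by $\E\langle\omega,z\rangle^{\eta r}$. Since $M\le N$, each homogeneous component of \eqref{eq:restr} is a sum of a bounded number of terms of the form
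$$O(n^2)\prod_{i=1}^j\E\langle\omega,z\rangle^{r_i},\qquad r_i\ge1.$$

By Lemma~\ref{l:weights}, a monomial in $k_i$ distinct variables has coefficient $O(n^{-k_i})$ in the $i$-th factor. Consider a monomial in $k$ distinct variables in the product. It arises in boundedly many ways from monomials of the factors, with $k_i\ge1$ and $\sum k_i\ge k$. Each way contributes
$$O\big(n^{2-\sum k_i}\big)=O\big(n^{2-\max(j,k)}\big).$$
This is the bound required in Lemma~\ref{l:mono}.

For $k=1$, only the first term of \eqref{eq:restr} contributes at order $n$. By the last assertion of Lemma~\ref{l:weights}, the values of $\omega^a_1$ other than $0,\pm1$ are negligible. So the restriction to $z^a_1$, divided by $\hat n_a$, converges to \eqref{eq:Psi}.

For $k=2$, only the first two terms contribute at order $1$. The mixed part of the first term is
$$n^2\,\E\big[\psi_n(\omega^a_1z+\omega^b_2w)-\psi_n(\omega^a_1z)-\psi_n(\omega^b_2w)\big].$$
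The bracket vanishes unless both coordinates are nonzero, and again only the values $\pm1$ matter. The limit is the first part of \eqref{eq:Xi}. In the second term we need $k_1=k_2=1$, so that one of $\omega,\omega'$ supplies the powers of $z$ and the other supplies the powers of $w$. These two choices cancel the factor $\frac12$, and the limit is the second part of \eqref{eq:Xi}.

Thus $\log\chi_V(h_nz)$ is tame, and Proposition~\ref{p:transfer} applies. For a tensor product the logarithms of the characters add. The last assertion follows from the analyticity of $\psi$.
\end{proof}

\subsection{Symmetric pairs}
Suppose that the moments of $m[\la]$ converge, and let $K_\la$ be the inverse of the limiting Cauchy series. Put
$$R_\la(z)=K_\la(z)-K_0(z),\qquad L_\la(z,w)=\log\frac{K_\la(z)^\eta-K_\la(w)^\eta}{K_0(z)^\eta-K_0(w)^\eta}.$$
For $h=1$, the series $R_\la$ is the quantized $R$-transform of \cite{BG1}.

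\begin{corollary}\label{c:sym}
The following representations are asymptotically Gaussian.

\textup{(a)} The restriction of $V_\la$ from $U(N)$ to $SO(N)$, or to $Sp(N)$ for even $N$, with
$$\Psi'(z)=R_\la(z)-R_\la(-z),\qquad \Xi(z,w)=\sum_{\sigma,\sigma'}L_\la(\sigma z,\sigma'w).$$

\textup{(b)} The restriction from $SO(2N)$, $SO(2N+1)$ or $Sp(2N)$ to $U(N)$, with $\Psi'=2R_\la$ and $\Xi=L_\la$.

\textup{(c)} The restriction from a unitary, orthogonal or symplectic group of rank $N$ to a block-diagonal subgroup $H_1\times H_2$, where $n_a/N\to q_a>0$, with $\Psi_a'=R_\la/q_a$ and $\Xi_{ab}=L_\la$.

\textup{(d)} The tensor product $V_\la\otimes V_{\tilde\la}$ of two such sequences for any classical group, with $\Psi'=R_\la+R_{\tilde\la}$ and $\Xi=L_\la+L_{\tilde\la}$.
\end{corollary}

\begin{proof}
In all cases the degree is $1$, so $\theta_{ab}^{\sigma\sigma'}=0$. Also $\eps>0$, so $\psi'=R_\la/\eps$ and $\Lambda=L_\la/\eps$. Recall that $\psi$ and $\Lambda$ are even in each variable when $\eta=2$. Take $n=N$.

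In (a) we have $\eps=\kappa=\tau=\theta^\pm=1$. In (b) we have $\tau=1$ and $\eps=\kappa=\theta^\pm=\frac12$. In (c) we have $\eps=\kappa=1/\eta$ and $\tau_a=1/(\eta q_a)$, while $(\theta_a^+,\theta_a^-)$ is $(1,0)$ for $\eta=1$ and $(\frac12,\frac12)$ for $\eta=2$. The identity homomorphism has the parameters of (c) with $q_a=1$, which gives (d).
\end{proof}

For $h_n=1$, the laws of large numbers in (c) and (d) are due to \cite{BG1}. For unitary groups, the fluctuations in (d) and those of one factor in (c) are due to \cite{BG2}.

Comparing (b) with (c), we see that the limit shape in (b) equals that of a restriction from $U(2N)$ to $U(N)$, for a highest weight with the same limiting measure. For $SO(2N+1)$ and rectangular $\la$, this corresponds to the coincidence of the limit shapes of symmetric and unrestricted boxed plane partitions, proved in \cite{Pa}.

\subsection{Kronecker coefficients}
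Let $N=n_1n_2$, and let $H=U(n_1)\times U(n_2)$ act on $\mathbb C^N=\mathbb C^{n_1}\otimes\mathbb C^{n_2}$. For a partition $\la$ with at most $N$ rows, the measure \eqref{eq:measure} is
$$\PP(\mu^1,\mu^2)=\frac{g(\la,\mu^1,\mu^2)\,s_{\mu^1}(1^{n_1})\,s_{\mu^2}(1^{n_2})}{s_\la(1^N)},$$
where $g$ is the Kronecker coefficient. We write $\la'$ for the conjugate partition.

\begin{corollary}\label{c:kron}
Let $h_n=1$ and $n_2/n_1\to q\in(0,\infty)$. Suppose that $|\la|/N\to\gamma_0<\infty$, and that $\la_i/N\to\alpha_i$ and $\la'_i/N\to\beta_i$ for each $i$. Put $\gamma=\gamma_0-\sum_i(\alpha_i+\beta_i)$ and
\begin{align*}
\psi(z)&=\gamma(e^z-1)+\sum_i\log\frac{1+\beta_i(e^z-1)}{1-\alpha_i(e^z-1)},\\
\Lambda(z,w)&=-(e^z-1)(e^w-1)\,\frac{\psi'(z)-\psi'(w)}{e^z-e^w}.
\end{align*}
Then the restriction of $V_\la$ is asymptotically Gaussian, with $\Psi_1=q\psi$, $\Psi_2=\psi/q$, $\Xi_{11}=q\Lambda$, $\Xi_{22}=\Lambda/q$ and
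$$\Xi_{12}(z,w)=\psi(z+w)-\psi(z)-\psi(w)+\Lambda(z,w).$$
\end{corollary}

\begin{proof}
Take $n=\sqrt N$. The weights are $e^1_i+e^2_{i'}$, so $M=N$ and $\eps_n=1/N$. The nonzero parameters are $\kappa=\theta^{++}_{12}=\theta^{++}_{21}=1$, $\theta_1^+=\tau_1=\sqrt q$ and $\theta_2^+=\tau_2=1/\sqrt q$.

For each diagonal box $(i,i)$ of $\la$, put $u_i=(\la_i-i+\frac12)/N$ and $v_i=(\la_i'-i+\frac12)/N$. The standard description of a partition by its Frobenius coordinates gives
$$N\big(m[\la]-m[0]\big)=\sum_i\big(\delta_{1/2+u_i}-\delta_{1/2-v_i}\big).$$
This signed measure has total mass zero, and its first moment is $|\la|/N\to\gamma_0$. For $r\ge2$, its $r$-th moment about $\frac12$ tends to $\sum_i(\alpha_i^r-(-\beta_i)^r)$, by dominated convergence, since $u_i,v_i=O(1/i)$. So \eqref{eq:xi} holds.

As the total mass is zero, in \eqref{eq:psi0} we may use the moments about $\frac12$ and replace $K_0(z)$ by $K_0(z)-\frac12=1/(e^z-1)$. This gives the stated $\psi$ and $\Lambda$, and Theorem~\ref{t:main} gives the rest.
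\end{proof}

Each of the two limit shapes is of the kind found in \cite{BBO} for characters of $U(\infty)$, and $\Xi_{12}$ describes the coupling between the diagrams. If all $\alpha_i$ and $\beta_i$ vanish, then $\Xi_{12}=0$ and the fluctuations are asymptotically independent. At the other extreme, if $\la$ is a single row and $n_1=n_2$, then $\mu^1=\mu^2$. In this case \eqref{eq:cov} indeed gives the same series for $(a,b)=(1,1)$ and $(1,2)$.

\section{Asymptotics II: when $M$ is at least of order $n^2$}\label{s:large}

For a large embedding, assumption \eqref{eq:xi} is only a choice of scale. If $G$ is unitary, let $\la^\circ$ be $\la$ with the mean of its coordinates subtracted. This twists $V_\la$ by a power of the determinant, which shifts each $\mu^a$ by a deterministic constant. For the other groups let $\la^\circ=\la$. Define
$$v_n=\frac M{n^2N\hat N}\big(\|\la^\circ+\rho\|_2^2-\|\rho\|_2^2\big).$$

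\begin{theorem}\label{t:large}
Let $\varphi$ have bounded degree and satisfy \eqref{eq:theta}, and let $\la$ be any sequence of highest weights of $G$.

\textup{(i)} Suppose that $n^2=O(M)$, and take $h_n=(1+v_n)^{-1/2}$. Then every subsequence has a further subsequence along which the restriction of $V_{\la^\circ}$ is asymptotically Gaussian, with compactly supported limit shapes.

\textup{(ii)} Suppose that $M/n^2\to\infty$ and $v_n\to\infty$. Then \textup{(i)} holds along the whole sequence, with $h=0$ and $\psi(z)=z^2/2$. The limit shape of $\mu^a$ is the semicircle law with variance $\tau_a(\theta_a^++\theta_a^-)$.

\textup{(iii)} Suppose that $M/n^2\to\infty$ and $v_n$ is bounded. Take $h_n=1$. If $G$ is unitary, shift $\la$ so that $\la_{\lceil N/2\rceil}=0$. Then every subsequence has a further subsequence along which Theorem~\ref{t:main} applies, with
$$\psi(z)=\gamma^+(e^z-1)+\gamma^-(e^{-z}-1)$$
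for some $\gamma^\pm\ge0$. The limit shape of $\mu^a$ is given by
\begin{equation}\label{eq:planch}
K_a(z)=\frac12\coth\frac z2+c^+e^z-c^-e^{-z},\qquad c^\pm=\tau_a(\theta_a^+\gamma^\pm+\theta_a^-\gamma^\mp).
\end{equation}
\end{theorem}

The shapes \eqref{eq:planch} are those of the Plancherel characters of $U(\infty)$, studied in \cite{BK}.

\begin{proof}
For $SO(2N)$ we may replace $\la_N$ by $|\la_N|$, which changes neither $m[\la]$ nor $v_n$. Put $P_r=\sum_i\big((\la^\circ_i+\rho_i)^r-\rho_i^r\big)$. We claim that, for $N\ge2$,
\begin{equation}\label{eq:cas}
P_2=\sum_i(\la_i^\circ)^2+2\sum_i\la_i^\circ\rho_i\ \ge\ \sum_i(\la_i^\circ)^2+\frac N2\sum_i|\la^\circ_i|.
\end{equation}
In the unitary case we have $2\sum_i\la_i^\circ\rho_i=\frac12\sum_{i,j}|\la_i-\la_j|$ and $\sum_j|\la_i-\la_j|\ge N|\la_i^\circ|$. In the other cases $\la$ and $\rho$ are nonnegative and decreasing, so Chebyshev's sum inequality gives $2\sum\la_i\rho_i\ge(N-1)\sum\la_i$. This proves \eqref{eq:cas}.

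Since $|\rho_i|\le N$, for $r\ge2$ we obtain
$$|P_r|\le r2^{r-1}\sum_i\big(N^{r-1}|\la^\circ_i|+|\la_i^\circ|^r\big)\le4^r\big(N^{r-2}P_2+P_2^{r/2}\big).$$
Let $\xi^{(n)}_r$ be the expression under the limit in \eqref{eq:xi}, for the weight $\la^\circ$. It vanishes if $r=1$ or if $\eta$ does not divide $r$. Otherwise it equals $\eta Mn^{-2}(h_n/\hat N)^rP_r$. With $h_n$ as in (i), it follows that
$$\xi_2^{(n)}=h_n^2v_n\le1,\qquad |\xi^{(n)}_r|\le4^r\Big(h_n^{r-2}+(n^2/M)^{r/2-1}\Big).$$

If $n^2=O(M)$, the last bound is exponential in $r$, uniformly in $n$. A diagonal argument and Theorem~\ref{t:main} give (i).

In (ii) we have $h=0$, $\eps=0$, $\xi_2=1$ and $\xi_r=0$ for $r\ne2$. By \eqref{eq:psi0}, $\psi(z)=z^2/2$. Then $K_a(z)=1/z+\tau_a(\theta_a^++\theta_a^-)z$, which characterizes the semicircle law.

Consider (iii), with $\la$ shifted as stated. If $G$ is unitary, put $k^\pm=\sum_i\max(\pm\la_i,0)$. Otherwise put $k^+=k^-=\sum_i\la_i$. A median minimizes the sum of absolute deviations, so \eqref{eq:cas} gives
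$$\sum_i|\la_i|\le\sum_i|\la_i^\circ|\le\frac{2P_2}N=\frac{2v_nn^2\hat N}M=o(N).$$
Hence the numbers $Mk^\pm/(n^2\hat N)$ are bounded. Pass to a subsequence along which they converge to $\gamma^\pm$.

The nonzero coordinates of $\la$ have absolute value at least $\frac12$. So there are $o(N)$ of them, and each has size $o(N)$. By monotonicity, the positive ones come first and the negative ones, which occur only in the unitary case, come last. At each such coordinate, both $\rho_i/\hat N$ and $(\la_i+\rho_i)/\hat N$ equal $\frac12\operatorname{sgn}\la_i+o(1)$, uniformly in $i$. The mean value theorem now shows that \eqref{eq:xi} holds for $\la$, with
$$\xi_r=r\,2^{1-r}\big(\gamma^++(-1)^r\gamma^-\big).$$
Since $\eps=0$, formula \eqref{eq:psi0} gives
$$\psi(z)=\frac{\gamma^+}{K_0(z)-\frac12}-\frac{\gamma^-}{K_0(z)+\frac12}=\gamma^+(e^z-1)+\gamma^-(e^{-z}-1).$$
Formula \eqref{eq:planch} follows from \eqref{eq:K} and \eqref{eq:Psi}.
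\end{proof}

Finally, fix a partition $\nu$ of $d$, and let $H=U(n)$ act on the Schur module $\mathbb C^N=S_\nu(\mathbb C^n)$. The restriction of $V_\la$ is the plethysm $S_\la(S_\nu(\mathbb C^n))$. Here $M=N$ has order $n^d$. So part (i) of Theorem~\ref{t:large} applies for $d\ge2$, and parts (ii) and (iii) apply for $d\ge3$.

\begin{corollary}\label{c:pleth}
Let $d\ge3$ and $h_n=1$. For any partitions $\la$ with $|\la|/n^2\to\gamma<\infty$, the representation $S_\la(S_\nu(\mathbb C^n))$ is asymptotically Gaussian with
$$\Psi(z)=d\gamma(e^z-1),\qquad \Xi(z,w)=-d\gamma(e^z-1)(e^w-1).$$
Thus the limit shape and the limiting fluctuations are those of the tensor power $(\mathbb C^n)^{\otimes d|\la|}$, whatever the shapes of $\la$ and $\nu$.
\end{corollary}

\begin{proof}
The coordinates of $\omega$ are nonnegative and sum to $d$. Hence $n\E\omega_1=d$ and $n(n-1)\E\omega_1\omega_2=d^2-n\E\omega_1^2$. By Lemma~\ref{l:weights}, $\theta^+=d$ and $\theta^{++}=d(d-1)$. The other $\theta$'s vanish, and $\kappa=\tau=1$.

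Since $|\la|=o(N)$, we have $\la_{\lceil N/2\rceil}=0$ and $P_2\le|\la|^2+N|\la|=O(Nn^2)$. So $v_n$ is bounded, and the proof of Theorem~\ref{t:large}(iii) gives $\psi(z)=\gamma(e^z-1)$ along the whole sequence. By \eqref{eq:psi0}, $\Lambda(z,w)=-\gamma(e^z-1)(e^w-1)$. Substitution into \eqref{eq:Psi} and \eqref{eq:Xi} gives the stated data.

The logarithm of the normalized character of the tensor power is
$$d|\la|\log\Big(1+\frac1n\sum_i(e^{z_i}-1)\Big),$$
and Proposition~\ref{p:transfer} gives the same data for it.
\end{proof}

\end{document}
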